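\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{op}[theorem]{Open Question}

\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\trel}{t_{\textup{rel}}}
\newcommand{\tls}{t_{\textup{LS}}}
\newcommand{\dtv}{d_{\textup{T.V.}}}
\newcommand{\Poi}{\textup{Poiss}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\erf}{erf}

\title{The Limit Profile of Transposition Shuffles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the shuffle that transposes each pair of positions at its own rate. Under either of two conditions on the motion of one card, we prove that the deck has the same limit profile as $n$ independent cards, and we approximate its law in total variation. The first condition asks that the log-Sobolev time be $o(\trel\log n/(\log\log n)^2)$. It gives cutoff with a Gaussian profile on the hypercube, on all discrete tori and on the path. The second is a mean-field condition that includes star transpositions. It gives the profile of biased random transpositions, which disproves a conjecture of Nestoridi and Yan.
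\end{abstract}

\section{Introduction}
A shuffle with cutoff becomes random during a short window of time, and its limit profile records the distance from uniform inside that window. Teyssier \cite{T} found the profile of random transpositions, sharpening the theorem of Diaconis and Shahshahani \cite{DS}, and later treated conjugacy invariant walks \cite{T2}. Nestoridi \cite{N} proved that star transpositions have the same profile $\dtv(\Poi(1+e^{-c}),\Poi(1))$, using that the two shuffles commute and have explicit eigenvalues. Arfaee and Nestoridi \cite{AN} carried this comparison over to $k$-star shuffles with $k=o(n)$. Jain and Sawhney \cite{JS} and Jain and Nestoridi \cite{JN} proved hitting-time mixing for random and star transpositions. Nestoridi and Yan \cite{NY} proved cutoff for biased random transpositions and conjectured a profile.

Less is known without such algebraic structure. Cutoff was proved on the path by Lacoin \cite{L} (see \cite{TY} for inhomogeneous rates) and on the cycle by Defant \cite{D}. Hermon and Salez \cite{HS} found the order of the mixing time on the hypercube, and general upper bounds appear in \cite{AK,A}. For the exclusion process, in which labels are forgotten, Chen \cite{C} found the profile on tori of fixed dimension, and Hermon, Kozma and Salez \cite{HKS} proved cutoff for a class of graphs that leaves out the hypercube. This paper determines the profile of the fully labelled deck for two large classes of rates. No symmetry, commutation or formula for the spectrum is needed.

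We now fix notation. Let $w(x,y)=w(y,x)\geq0$ be the weights of a connected graph on $[n]$. The \emph{transposition shuffle}, or interchange process, swaps the cards in positions $x$ and $y$ at rate $w(x,y)$. Card $x$ starts in position $x$ and is in position $\sigma_t(x)$ at time $t$. We write $h_t$ for the density of $\sigma_t$ with respect to the uniform measure $U$ on $S_n$. Norms of functions on $S_n$ refer to $U$, so the total variation distance is $d(t)=\frac12\|h_t-1\|_1$. All objects depend on $n$, and $n\to\infty$.

\begin{definition}
The shuffle has cutoff at $t_n$ with window $w_n=o(t_n)$ and limit profile $\Phi$ if $d(t_n+cw_n)\to\Phi(c)$ for all $c\in\R$, where $\Phi(-\infty)=1$ and $\Phi(+\infty)=0$.
\end{definition}

A single card performs a random walk with transition matrices $p_t=e^{-tL}$, where $L$ is the graph Laplacian. Let $0<\gamma_1\leq\dots\leq\gamma_{n-1}$ be the nonzero eigenvalues of $L$, and set
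\[\trel=1/\gamma_1,\qquad \xi(t)=n\sum_{j=1}^{n-1}e^{-2\gamma_jt}.\]
Let $d^{\,\textup{ind}}(t)$ be the total variation distance between $\bigotimes_xp_t(x,\cdot)$ and the uniform measure on $[n]^n$. This is the distance from equilibrium of $n$ independent cards.

\begin{definition}
The log-Sobolev time $\tls$ is the least $\beta$ such that
\[\sum_xg(x)^2\log\frac{n\,g(x)^2}{\sum_yg(y)^2}\leq\beta\sum_{x<y}w(x,y)(g(x)-g(y))^2\quad\text{for all nonzero }g\in\R^n.\]
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $t=t(n)$ satisfy $\xi(t)=O(1)$, and assume one of the following.
\begin{itemize}
\item[\textup{(LS)}] $\tls=o\big(t/(\log\log n)^2\big)$.
\item[\textup{(MF)}] $\max_xp_t(x,x)=O(1/n)$, and $\max_{x\neq y}p_u(x,y)\leq n^{-1+o(1)}$ uniformly for $t/\log^3n\leq u\leq t$.
\end{itemize}
Then, with $\psi(\sigma)=\prod_{x=1}^n np_t(x,\sigma(x))$,
\begin{equation}\label{concl}
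\|h_t-\psi\|_1\to0\qquad\text{and}\qquad d(t)-d^{\,\textup{ind}}(t)\to0.
\end{equation}
\end{theorem}

Every graph satisfies $\tls=O(\trel\log n)$ \cite{DSC}. The next statement therefore excludes only graphs whose log-Sobolev time is within a factor $(\log\log n)^2$ of the largest possible.

\begin{corollary}\label{gauss}
If $\tls=o\big(\trel\log n/(\log\log n)^2\big)$, then
\[\sup_{t\geq0}\Big|d(t)-\erf\big(\sqrt{\xi(t)/8}\big)\Big|\to0 .\]
In particular, with unit rates, $d\big((\log(mn)+c)/(2\gamma_1)\big)\to\erf(e^{-c/2}/\sqrt8)$ for
\begin{enumerate}
\item the hypercube $\{0,1\}^D$, where $\gamma_1=2$ and $m=D$;
\item the torus $\mathbb Z_N^D$, for any $N\geq3$ and $D\geq1$ with $n=N^D\to\infty$, where $\gamma_1=2-2\cos(2\pi/N)$ and $m=2D$;
\item the path, where $\gamma_1=2-2\cos(\pi/n)$ and $m=1$.
\end{enumerate}
\end{corollary}

To our knowledge all three profiles are new, and so is cutoff on the hypercube and on tori with $D\geq2$. Some restriction on $\tls$ is necessary, since random transpositions have a Poisson profile. Condition (MF) covers the Poisson case, and we also prove Theorem \ref{main} in discrete time under (MF).

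\begin{corollary}\label{poisson}
Fix $c\in\R$ and consider the following discrete-time shuffles.
\begin{enumerate}
\item With probability $1/n$ do nothing, and otherwise apply a uniform transposition among those that move one of the positions $1,\dots,k$. If $k/n\to\kappa\in[0,1)$, then the distance after $\lfloor\frac{2n-k-1}{2(n-1)}n(\log n+c)\rfloor$ steps tends to
\[\dtv\big(\Poi((1-\kappa)(1+e^{-c})),\Poi(1-\kappa)\big).\]
\item Fix $\delta\in(0,1)$. Give half of the positions probability $(1+\delta)/n$ and the other half probability $(1-\delta)/n$, and swap two independently chosen positions. The distance after $\lfloor\frac n{2(1-\delta)}(\log n+c)\rfloor$ steps tends to
\[\dtv\big(\Poi(\tfrac12(1+e^{-c})),\Poi(\tfrac12)\big).\]
\end{enumerate}
\end{corollary}

The case $k=1$ is the theorem of \cite{N}. The limit in the second part is strictly larger, for every $c$, than the limit $\dtv(\Poi(1+\frac12e^{-c}),\Poi(1))$ predicted by \cite[Conjecture 1.6]{NY}.

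Our main lemma takes the place of the comparison lemma of \cite{N}. It requires only upper bounds, so that operator inequalities can replace diagonalization. Let $h^{\leq K}$ be the orthogonal projection of $h_t$ onto the span of the functions that depend on the positions of at most $K$ cards.

\begin{lemma}\label{key}
Suppose that $\xi=\xi(t)=O(1)$ and $\max_xp_t(x,x)=O(1/n)$. Suppose also that
\[\|h^{\leq K}\|_2^2\leq\sum_{k=0}^K\frac{\xi^k}{k!}+o(1)\ \text{ for each }K,\qquad\lim_{K\to\infty}\limsup_{n\to\infty}\|h_t-h^{\leq K}\|_1=0.\]
Then \eqref{concl} holds.
\end{lemma}

The inequalities that we use come from the octopus inequality of Caputo, Liggett and Richthammer \cite{CLR}, through the smoothing method of \cite{AK,HS} in the sharp form of \cite{HKS}. The idea of combining smoothing with a low-density estimate is used for exclusion in \cite{HKS}. The kernel $np_t$ serves as a predictor for the labelled deck in \cite{D}, and an $L^2$ approximation of the density gives the profile of the Rudvalis shuffle in \cite{J}.

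Lemma \ref{key} is proven in Section \ref{s:key}. Section \ref{s:rep} collects the tools from representation theory. Sections \ref{s:ls} and \ref{s:mf} prove Theorem \ref{main} under (LS) and (MF), and Section \ref{s:ex} proves the corollaries. Section \ref{s:op} discusses the cases that remain open, notably sparse expanders.

\section{The proof of the main lemma}\label{s:key}
In Sections \ref{s:key}--\ref{s:mf} we rescale the rates so that $t=\log n$. Then $\xi=O(1)$ gives
\begin{equation}\label{gap}
e^{-\gamma_1t}\leq Cn^{-1/2},\qquad\gamma_1\geq\tfrac12-o(1).
\end{equation}
Here and below $C$ is a constant that may change from line to line. Let $\tau_{xy}$ be the transposition of the positions $x,y$. For a symmetric matrix $P$, put
\[\cL_P=\sum_{x<y}P(x,y)(1-\tau_{xy}),\qquad\cL=\cL_w,\]
so that $h_v=e^{-v\cL}h_0$. Functions on $[n]$ or on tuples of positions carry the counting inner product.

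Put $q_u=p_u-1/n$, $a=nq_t$ and $\chi(x)=\frac1n\sum_ya(x,y)^2=nq_{2t}(x,x)$. The matrix $a$ is positive semidefinite and has zero row sums. The hypotheses of Lemma \ref{key} give
\begin{equation}\label{abound}
|a(x,y)|\leq C,\qquad\sum_x\chi(x)=\xi,\qquad\chi(x)\leq e^{-\gamma_1t}a(x,x)\leq Cn^{-1/2}.
\end{equation}
Let $e_k(\sigma)$ be the $k$-th elementary symmetric polynomial in the numbers $a(x,\sigma(x))$. Then $\psi=\sum_ke_k$, and we set $\psi_K=\sum_{k\leq K}e_k$. These functions are defined for every map $\sigma:[n]\to[n]$. We write $\E_*$ for expectation over a uniform map, and $\E_U$ for expectation over a uniform permutation.

The next lemma is the heat flow argument of Carlen, Lieb and Loss \cite{CLL}, applied to general rates.

\begin{lemma}\label{cll}
For functions $F_x\geq0$ and $u>0$,
\[\E\prod_xF_x(\sigma_u(x))\leq\prod_x\big(p_uF_x^2\big)(x)^{1/2}.\]
Letting $u\to\infty$ gives $\E_U\prod_xF_x(\sigma(x))\leq\prod_x(\frac1n\sum_yF_x(y)^2)^{1/2}$.
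\end{lemma}
\begin{proof}
We may assume that $F_x>0$. Let $g_x=(p_{u-v}F_x^2)^{1/2}$, $G_v(\sigma)=\prod_xg_x(\sigma(x))$ and $r_{xy}=g_x(\sigma(y))/g_x(\sigma(x))$. Then
\[\frac{(\partial_v-\cL)G_v}{G_v}=\sum_{x<y}w(\sigma(x),\sigma(y))\Big(\frac{1-r_{xy}^2}2+\frac{1-r_{yx}^2}2+r_{xy}r_{yx}-1\Big)\leq0.\]
Hence $\E G_v(\sigma_v)$ is nonincreasing on $[0,u]$.
\end{proof}

\begin{lemma}\label{moments}
For fixed $K$, we have $\E_U|\psi_K-1|=\E_*|\psi_K-1|+o(1)$ and $\E_U\psi_K^2=\sum_{k\leq K}\xi^k/k!+o(1)$.
\end{lemma}
\begin{proof}
Let $Y_r=\sum_xa(x,\sigma(x))^r$. We first show that each joint moment of the $Y_r$ has the same value under $\E_U$ and $\E_*$, up to $o(1)$. Such a moment is a fixed linear combination of terms
\[(1+o(1))\,n^{-m}\sum\prod_{l=1}^ma(x_l,y_l)^{r_l}.\]
In both cases the $x_l$ are distinct. Under $\E_U$ the $y_l$ are also distinct. Removing these constraints by inclusion--exclusion gives unrestricted sums indexed by bipartite multigraphs with $m$ edges. In both cases the perfect matching has coefficient $1$.

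Each such sum, with its factor $n^{-m}$, is a product over connected components. By \eqref{abound}, a single edge contributes $O(1)$. Consider a component with $m'\geq2$ edges. If it has at most $m'$ vertices, it contributes at most $Cn^{-2}\sum|a(x,y)|=O(n^{-1/2})$. Otherwise it is a tree, and we sum first over two leaves. This gives zero if one of their edges has exponent $1$, and at most $C\xi\max\chi=o(1)$ if not. So only the matching survives, as claimed.

Under $\E_*$, each $Y_r$ is a sum of independent bounded variables with bounded total mean and variance. It therefore has bounded exponential moments, and every subsequential limit of $(Y_1,\dots,Y_K)$ is determined by its moments. The same limit then holds under $\E_U$. Since $\psi_K$ is a fixed polynomial in $Y_1,\dots,Y_K$, the first claim follows. For the second, the $e_k$ are orthogonal under $\E_*$, and $\E_*e_k^2=\sum_{|S|=k}\prod_{x\in S}\chi(x)=\xi^k/k!+o(1)$.
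\end{proof}

\begin{lemma}\label{corr}
For fixed $k$, we have $\langle h_t,e_k\rangle\geq\xi^k/k!-o(1)$.
\end{lemma}
\begin{proof}
Let $\phi_j$ be orthonormal eigenvectors of $L$ for the $\gamma_j$. Choose $j_1,\dots,j_k$ independently, with law $ne^{-2t\gamma_j}/\xi$, and write $\mathbf E$ for this average. Let $\Gamma=\sum_l\gamma_{j_l}$, and let $F$ be the restriction of $\phi_{j_1}\otimes\dots\otimes\phi_{j_k}$ to tuples of distinct positions. Expanding $q_t$ in eigenvectors gives
\[\langle h_t,e_k\rangle=\frac{\xi^k}{k!}\,\mathbf E\big[e^{t\Gamma}\langle F,e^{-t\cL}F\rangle\big].\]
The quantity in brackets is nonnegative, so we may assume that $\xi$ is bounded below. Then $\mathbf E\phi_j(x)^2=\chi(x)/\xi\leq Cn^{-1/2}$, which gives $\mathbf E(1-\|F\|^2)=O(n^{-1/2})$. Also $\mathbf E\Gamma=O(1)$, because the eigenvalues above $2$ contribute $O(n^{-2})$.

Moves to empty positions contribute at most $\Gamma$ to $\langle F,\cL F\rangle$. Swaps of two of the $k$ cards contribute at most
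\[Z=\sum_{l<m}\sum_{x<y}w(x,y)\big(\phi_{j_l}(x)\phi_{j_m}(y)-\phi_{j_l}(y)\phi_{j_m}(x)\big)^2.\]
Using $\phi(x)\phi'(y)-\phi(y)\phi'(x)=\phi(x)(\phi'(y)-\phi'(x))-\phi'(x)(\phi(y)-\phi(x))$ and independence, we get $\mathbf EZ=O(n^{-1/2})$. So with probability $1-o(1)$ we have $\Gamma\leq\log n$, $Z\leq n^{-1/4}$ and $\|F\|^2\geq1-n^{-1/4}$. On this event, Jensen's inequality gives
\[e^{t\Gamma}\langle F,e^{-t\cL}F\rangle\geq\|F\|^2\exp\big(t\Gamma-t(\Gamma+Z)/\|F\|^2\big)=1-o(1).\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
We have $\langle h^{\leq K},\psi_K\rangle=\langle h_t,\psi_K\rangle$. The first hypothesis on $h^{\leq K}$ and Lemmas \ref{moments} and \ref{corr} therefore give
\[\|h^{\leq K}-\psi_K\|_2^2=\|h^{\leq K}\|_2^2-2\langle h_t,\psi_K\rangle+\|\psi_K\|_2^2\leq o(1).\]
For complex $z$ with $|z|=2$, Lemma \ref{cll} gives
\[\E_U\prod_x|1+za(x,\sigma(x))|\leq\prod_x(1+4\chi(x))^{1/2}\leq e^{2\xi},\]
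and the same bound holds under $\E_*$ by Cauchy--Schwarz. By Cauchy's formula, $|\psi-\psi_K|$ has mean at most $2^{-K}e^{2\xi}$ under both measures. Letting $n\to\infty$ and then $K\to\infty$ proves $\|h_t-\psi\|_1\to0$. Since $d^{\,\textup{ind}}(t)=\frac12\E_*|\psi-1|$, Lemma \ref{moments} gives the second conclusion.
\end{proof}

\section{Representation theory and the octopus inequality}\label{s:rep}
For self-adjoint elements of the group algebra, $X\preceq Y$ means that $Y-X$ is positive semidefinite in every representation. An inequality on a subspace refers to quadratic forms. For $B\subseteq[n]$, let $w^B$ be the electrical reduction of $w$ to $B$. Its Dirichlet form at $g\in\R^B$ is the minimum of $\langle\tilde g,L\tilde g\rangle$ over the extensions $\tilde g$ of $g$ to $[n]$.

\begin{lemma}[\cite{CLR} and {\cite[Section 2.3]{HKS}}]\label{oct}
We have $\cL_{w^B}\preceq\cL$ for every nonempty $B$. Moreover, $\cL_{P^2}\preceq2\cL_P$ for every symmetric stochastic matrix $P$, and $\cL_{p_u}\preceq u\cL$ for every $u>0$.
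\end{lemma}

The first claim is the octopus inequality, applied to the vertices outside $B$ one at a time. We write $\cL_u=\cL_{p_u}/u$ and $\ell_u=(I-p_u)/u$.

For a partition $\lambda$ of $n$, let $V_\lambda$ be the irreducible representation, $d_\lambda$ its dimension, and $\Lambda_\lambda$ the least eigenvalue of $\cL$ on it. We call $k=n-\lambda_1$ the \emph{level} of $\lambda$, and set
\[W_k(v)=\sum_{\lambda_1=n-k}d_\lambda\tr_{V_\lambda}e^{-2v\cL}.\]
This is the squared norm of the part of $h_v$ of level $k$. We use the following standard facts (see \cite{F,OV}).
\begin{itemize}
\item[(R1)] Let $\mathcal M_k$ be the space of functions of $k$ distinct positions. It contains exactly the $V_\lambda$ of level at most $k$. If $\lambda=(n-k,\bar\lambda)$, then the multiplicity of $V_\lambda$ is $d_{\bar\lambda}$, and $d_\lambda\leq\binom nkd_{\bar\lambda}$.
\item[(R2)] On $V_\lambda$, the element $\sum_{x<y}\tau_{xy}$ is a scalar, at most $n(\lambda_1-1)/2$. For $z\notin B$, the Jucys--Murphy element $\sum_{y\in B}\tau_{zy}$ has eigenvalues at most $\lambda_1$.
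\item[(R3)] Let $\nu$ be a partition of $b$, and let $A$ be symmetric with eigenvalues $\alpha_j$. Write $A^{(i)}$ for $A$ acting on the $i$-th factor of $(\R^n)^{\otimes b}$. By Schur--Weyl duality, on tensors that are $\nu$-isotypic under permutation of the factors, the eigenvalues of $\sum_iA^{(i)}$ are sums $\sum_jm_j\alpha_j$ with $0\leq m_j\leq\nu_1$ and $\sum_jm_j=b$.
\end{itemize}
By (R1), $h^{\leq K}$ is the part of $h_t$ of level at most $K$, and $\sum_{\lambda_1=n-k}d_\lambda^2\leq n^{2k}$. Let $H_k$ be the part of $\mathcal M_k$ of level $k$. Then
\begin{equation}\label{Wk}
W_k(v)\leq\binom nk\tr_{H_k}e^{-2v\cL}.
\end{equation}
Summing over one coordinate is an equivariant map $\mathcal M_k\to\mathcal M_{k-1}$, so it vanishes on $H_k$. Extending functions by zero, we may thus regard $H_k$ as a subspace of $(\one^\perp)^{\otimes k}\subset(\R^n)^{\otimes k}$.

The next lemma compares $k$ cards with $k$ independent walks. An estimate of this kind for token graphs appears in \cite{Lew}. Define
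\[\omega_u(k)=\frac1{uk}\max_{|S|=k}\sum_{x,y\in S,\ x\neq y}p_u(x,y).\]

\begin{lemma}\label{free}
On $H_k$ we have $\cL_u\succeq\sum_{i=1}^k\ell_u^{(i)}-k\omega_u(k)$.
\end{lemma}
\begin{proof}
Compare the two Dirichlet forms at a function $f$ supported on distinct tuples. Moves to empty positions contribute equally to both. The remaining terms of $\cL_u$ are nonnegative. The remaining terms of $\sum_i\ell_u^{(i)}$ add up to $u^{-1}\sum_{\mathbf x}f(\mathbf x)^2\sum_{i\neq j}p_u(x_i,x_j)$.
\end{proof}

\begin{corollary}\label{crude}
For large $n$, every $\lambda$ of level $k\leq n/2$ satisfies $\Lambda_\lambda\geq k/20$.
\end{corollary}
\begin{proof}
Take $u=4$. By \eqref{gap}, $\rho=e^{-4\gamma_1}\leq1/7$. We have $\langle\one_S,p_4\one_S\rangle\leq k^2/n+\rho k$, and $4\ell_4\succeq1-\rho$ on $\one^\perp$. Hence $4\Lambda_\lambda\geq k(1-2\rho-k/n)\geq3k/14$.
\end{proof}

Let $\hat L$ be obtained from $L$ by replacing each eigenvalue $\gamma$ with $\min(\gamma,3)$. Since $(1-e^{-u\gamma})/u$ is increasing in $\gamma$ and at least $\gamma-u\gamma^2/2$, we have
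\begin{equation}\label{hatL}
\ell_u\succeq\hat L-5u.
\end{equation}

\begin{lemma}\label{trace}
If $\cL\succeq\sum_i\hat L^{(i)}-\delta k$ on $H_k$, then $W_k(t)\leq\big(n^{2\delta}(\xi+n^{-4})\big)^k/k!$.
\end{lemma}
\begin{proof}
By the min-max principle, the trace in \eqref{Wk} is at most $(e^{2t\delta}\tr_{\one^\perp}e^{-2t\hat L})^k$. Also $n\tr_{\one^\perp}e^{-2t\hat L}\leq\xi+n^{-4}$.
\end{proof}

\section{Shuffles with a log-Sobolev inequality}\label{s:ls}
In this section we assume (LS), so $\beta=\tls=o(\log n/(\log\log n)^2)$. We use Gross's lemma \cite{G} (see also \cite{DSC}) in the following form. Suppose that
\[\Ent(f^2)\leq A\langle f,\cL f\rangle+A'\|f\|_2^2\]
for all functions $f$ of a given set of cards, where $\Ent(g)=\E_U[g\log(g/\E_Ug)]$. Then for $g\geq0$ in this class and $1<p<2$,
\begin{equation}\label{gross}
\|e^{-v\cL}g\|_2\leq e^{A'}\|g\|_p\qquad\text{when }v=\frac A4\log\frac1{p-1}.
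\end{equation}
Indeed, with $p(v)=1+(p-1)e^{4v/A}$, the derivative of $\log\|e^{-v\cL}g\|_{p(v)}$ is at most $A'p'(v)/p(v)^2$.

For one card, \eqref{gross} holds with $A=\beta$ and $A'=0$. Applied to an indicator at time $u/2$, it gives
\begin{equation}\label{sse}
\langle\one_S,p_u\one_S\rangle\leq|S|\,(|S|/n)^{\tanh(u/\beta)}.
\end{equation}
Take $|S|=1$ and $u_1=\beta\log\log n=o(t)$. Since $q_{u_1}$ is positive semidefinite, we get for large $n$
\begin{equation}\label{u1}
|nq_{u_1}(x,y)|\leq\tfrac12,\qquad|nq_t(x,y)|\leq e^{-\gamma_1(t-u_1)}=o(1).
\end{equation}

We first bound the high levels. The next lemma uses the martingale method of Lee and Yau \cite{LY}, with the octopus inequality controlling each step.

\begin{lemma}\label{lsi}
If $f$ depends on the positions of $k$ cards and $1\leq m\leq n$, then
\[\Ent(f^2)\leq2\beta\log(n/m)\,\langle f,\cL f\rangle+\frac{mk\log n}n\|f\|_2^2.\]
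\end{lemma}
\begin{proof}
The log-Sobolev time of $w^B$ is at most $\beta$. To see this, write the entropy of $g^2$ on $B$ as $\min_{c>0}\sum_{x\in B}(g^2\log(g^2/c)-g^2+c)$. The summands are nonnegative, so the entropy can only increase when $g$ is extended to $[n]$.

Assume that $f\geq0$ and $\|f\|_2=1$, and sample $\sigma$ from $f^2U$. Condition on the cards in the positions outside $B$. Let $D(B)$ be the expected relative entropy of the remaining arrangement with respect to the uniform one. Let $\pi(i,z)$ be the conditional probability that the remaining card $i$ is in position $z\in B$. This matrix is doubly stochastic. By the chain rule and the log-Sobolev inequality on $B$,
\begin{align*}
\sum_{z\in B}\big(D(B)-D(B\setminus z)\big)&=\E\sum_i\sum_{z\in B}\pi(i,z)\log\big(|B|\pi(i,z)\big)\\
&\leq\beta\sum_{\{x,y\}\subseteq B}w^B(x,y)\,\E\sum_i\Big(\sqrt{\pi(i,x)}-\sqrt{\pi(i,y)}\Big)^2.
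\end{align*}
Up to a common normalization, the two square roots are the conditional $L^2$ norms of $f$ and of $\tau_{xy}f$ on the event $\sigma(i)=x$. By the triangle inequality, the last expectation is at most $\|f-\tau_{xy}f\|_2^2$. So the right side is at most $2\beta\langle f,\cL_{w^B}f\rangle\leq2\beta\langle f,\cL f\rangle$.

Let $D_j$ be the average of $D(B)$ over $|B|=j$. We have shown that $j(D_j-D_{j-1})\leq2\beta\langle f,\cL f\rangle$. Also $D_n=\Ent(f^2)$. Finally $D_m\leq(mk/n)\log n$, since a uniform set of size $m$ contains on average $mk/n$ of the $k$ cards. Summing over $j>m$ finishes the proof.
\end{proof}

\begin{lemma}\label{highLS}
We have $\sum_{k>n^{0.99}}W_k(t)\to0$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lsi} and \eqref{gross} with $m=\lfloor n/\log^2n\rfloor$ and $p=1+1/\log^2n$. The initial density of any $k$ cards has $L^p$ norm at most $e^{k/\log n}$. So at a time $u_2=O(\beta(\log\log n)^2)=o(t)$, its squared $L^2$ norm is at most $e^{4k/\log n}$. The average of this squared norm over the choice of the cards is $\tr_{\mathcal M_k}e^{-2u_2\cL}$.

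For $n^{0.99}<k\leq n/2$, Corollary \ref{crude} and \eqref{Wk} now give
\[W_k(t)\leq\binom nke^{4k/\log n}e^{-(t-u_2)k/10}\leq n^{-k/20}.\]
For $k>n/2$, \eqref{u1} gives $u_1\cL\succeq\frac1{2n}\sum_{x<y}(1-\tau_{xy})$, so $\Lambda_\lambda\geq n/(8u_1)$ by (R2). Using the norm bound for all $n$ cards, these levels contribute at most $e^{4n/\log n}e^{-(t-u_2)n/(4u_1)}\to0$.
\end{proof}

For the low levels, smoothing at a fixed time $u$ loses a power of $n$ per card. The next lemma recovers this loss. Fix $u=1/100$, and choose $s=2^{-j}u$ with $1/2\leq s\log^2n\leq1$. By Lemma \ref{oct},
\[\cL\succeq\cL_s=\cL_u+\Delta,\qquad\text{where }\Delta\succeq0.\]
Let $\Pi$ be the projection of $\R^n$ onto the eigenvectors of $L$ with eigenvalue at most $4$.

\begin{lemma}\label{delta}
For the diagonal action of $S_n$ on $(\R^n)^{\otimes k}$,
\[\Delta\succeq\sum_{i=1}^k\big((\ell_s-\ell_u)\Pi\big)^{(i)}-k^2n^{-1/2+o(1)}.\]
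\end{lemma}
\begin{proof}
Write $\Delta=\sum_{x<y}c(x,y)(1-\tau_{xy})$, where $\sum_y|c(x,y)|\leq\kappa=3\log^2n$. For $I\subseteq[k]$, let $\Delta_I\succeq0$ and $\tau^I_{xy}$ denote the actions on the factors in $I$. Thus $\Delta_{\{i\}}=(\ell_s-\ell_u)^{(i)}$. For $i\in I$,
\[X=\Delta_I-\Delta_{I\setminus i}-\Delta_{\{i\}}=-\sum_{x<y}c(x,y)\big(1-\tau_{xy}^{I\setminus i}\big)\big(1-\tau_{xy}^{\{i\}}\big).\]
Each product on the right is positive semidefinite. The operator $1-\tau_{xy}^{I\setminus i}$ is at most twice the indicator that some coordinate lies in $\{x,y\}$. Hence $\sum|c(x,y)|(1-\tau_{xy}^{I\setminus i})\preceq2k\kappa$. By \eqref{u1},
\[\eta=\max_x\Pi(x,x)\leq e^{4u_1}\max_xp_{u_1}(x,x)\leq n^{-1+o(1)},\]
and on $\R^n$ we have $1-\tau_{xy}\preceq2$ and $\Pi(1-\tau_{xy})\Pi\preceq4\eta$. By Cauchy--Schwarz,
\[\|X\Pi^{(i)}\|\leq\varepsilon:=\sqrt{4k\kappa\cdot8k\kappa\eta}\leq kn^{-1/2+o(1)}.\]
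Let $\bar\Pi=1-\Pi$. Since $\Delta_{I\setminus i}+\Delta_{\{i\}}$ commutes with $\Pi^{(i)}$, it follows that
\[\Delta_I\succeq\Pi^{(i)}\big(\Delta_{I\setminus i}+\Delta_{\{i\}}\big)+\bar\Pi^{(i)}\Delta_I\bar\Pi^{(i)}-2\varepsilon.\]
Apply this for $i=1,\dots,k$ in turn, inside each of the orthogonal blocks already formed. With $\Pi_J=\prod_{i\in J}\Pi^{(i)}\prod_{i\notin J}\bar\Pi^{(i)}$, the result is
\[\Delta_{[k]}\succeq\sum_{J\subseteq[k]}\Pi_J\Big(\Delta_{[k]\setminus J}+\sum_{i\in J}\Delta_{\{i\}}\Big)\Pi_J-2k\varepsilon.\]
Dropping the terms $\Delta_{[k]\setminus J}\succeq0$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} under \textup{(LS)}]
For $k\leq n^{0.99}$, \eqref{sse} gives
\[\omega_u(k)\leq100\,n^{-0.01\tanh(u/\beta)}=o(1/\log n).\]
If $n^{1/3}<k\leq n^{0.99}$, then Lemma \ref{free} and \eqref{hatL} allow $\delta=0.06$ in Lemma \ref{trace}. So $W_k(t)\leq(Cn^{0.12}/k)^k$, and these terms add up to $o(1)$.

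If $k\leq n^{1/3}$, we add the inequalities of Lemmas \ref{free} and \ref{delta}. The resulting one-card operator is $\ell_s\Pi+\ell_u\bar\Pi$. It is at least $\hat L-5s$, because $\ell_u\succeq3$ on the range of $\bar\Pi$. Hence Lemma \ref{trace} applies with $\delta=o(1/\log n)$, and $W_k(t)\leq(\xi+o(1))^k/k!$ uniformly. Together with Lemma \ref{highLS} and \eqref{u1}, this verifies the hypotheses of Lemma \ref{key}.
\end{proof}

\section{Mean-field shuffles}\label{s:mf}
In this section we assume (MF). Choose an integer $M=n^{o(1)}$ with $M\geq\log^4n$ such that $p_u(x,y)\leq M/n$ for $x\neq y$ and $\log^{-2}n\leq u\leq t$. Jensen's inequality in the spectral decomposition gives
\begin{equation}\label{diag}
q_u(x,x)\leq q_t(x,x)^{u/t}\leq(C/n)^{u/t}\qquad(0<u\leq t).
\end{equation}
Let $k_0=n/M^2$ and $s=\log^{-2}n$. For $k\leq k_0$ we have $\omega_s(k)\leq1/(sM)=o(1/\log n)$. Lemmas \ref{free} and \ref{trace} and \eqref{hatL} then give, uniformly,
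\begin{equation}\label{lowMF}
W_k(t)\leq(\xi+o(1))^k/k!\qquad(k\leq k_0).
\end{equation}

Now let $\lambda$ have level $k>k_0$. All error terms below are uniform in $\lambda$. Choose $J\to\infty$ so slowly that $M^{4^{J+1}}=n^{o(1)}$. By the pigeonhole principle, for some $1\leq j\leq J$ the numbers $r=M^{4^j}$ and $R=r^4$ are such that the rows $r+1,\dots,R$ of $\lambda$ contain at most $k/J=o(k)$ boxes. Let $\nu$ be the partition formed by the rows after row $R$, and let $b=|\nu|$. Then $\nu_1\leq n/R$.

A standard tableau of shape $\lambda$ is determined by the set of entries outside the first row, their distribution among the rows $2,\dots,R$ and $\nu$, and a standard tableau of shape $\nu$. Hence
\begin{equation}\label{dim}
d_\lambda^2\leq\binom nk^2R^{2k}\,b!\leq n^{b+o(k)}.
\end{equation}

\begin{lemma}\label{energy}
We have $\Lambda_\lambda\geq\frac b2+\frac b4\big(1-\frac bn\big)-o(k)$.
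\end{lemma}
\begin{proof}
Consider configurations of $b$ labelled cards in distinct positions, with $\lambda_\alpha$ of the other positions given colour $\alpha$, for each $\alpha\leq R$. Let $S$ be the set of positions of the labelled cards. By Pieri's rule, $V_\lambda$ occurs among the functions of a configuration that are $\nu$-isotypic under permutation of the labels. Let $f$ be such a function, of norm one.

Fix $u>0$ and let $P=p_u$. The event that $\{x,y\}$ meets $S$ is invariant under $\tau_{xy}$. So restricting each term $1-\tau_{xy}$ to this event can only decrease $\langle f,\cL_Pf\rangle$. The identity parts of the restricted terms add up to the total weight of the pairs that meet $S$. By \eqref{diag} and the Poincar\'e inequality, this weight is
\[\frac12\sum_{x\in S}(1-P(x,x))+\frac12\langle\one_S,(I-P)\one_S\rangle\geq\frac b2\big(1-e^{-u}-o(1)\big)+\frac b2\big(1-e^{-u\gamma_1}\big)\Big(1-\frac bn\Big).\]
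We claim that the transposition parts add up to at most $o(k)$. They are of three kinds.

\emph{Two labelled cards.} Fix $S$ and the colouring. The corresponding piece of $f$ is $\nu$-isotypic for the symmetric group of $S$. Writing $P(z,\cdot)$ as an integral of indicators and using (R2), we get $\sum_{y\in S\setminus z}P(z,y)\tau_{zy}\preceq\nu_1M/n$. The total is at most $bM/R=o(k)$.

\emph{A labelled card and a colour $\alpha\leq r$.} Fix the positions of all the other colours. The corresponding piece of $f$, extended by zero, is a $\nu$-isotypic tensor $g\in(\R^n)^{\otimes b}$. Its contribution is $\langle g,\sum_iA^{(i)}g\rangle$, where $A$ is $P$ with its diagonal set to zero. We have $\tr A^2\leq M$, so by (R3) and Cauchy--Schwarz the contribution is at most $\sqrt{b\nu_1M}\,\|g\|^2$. The total over the $r$ colours is at most $n\sqrt M/r=o(k)$.

\emph{A labelled card and a colour in $(r,R]$.} Each position has total weight at most $1$. So these terms add up to at most the number of positions with such a colour, which is $o(k)$.

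This proves the claim. Now use $u\cL\succeq\cL_P$ and \eqref{gap}, and take $u$ arbitrarily small.
\end{proof}

\begin{lemma}\label{linear}
For large $n$, we have $\Lambda_\lambda\geq k/300$.
\end{lemma}
\begin{proof}
By Corollary \ref{crude} and Lemma \ref{energy}, we may assume that $\lambda_1<n/2$ and $b<n/100$. Realize $V_\lambda$ in the span of the basis tensors of $(\R^n)^{\otimes n}$ in which $\lambda_\alpha$ positions have colour $\alpha$, for every $\alpha$. Let $f$ be a unit eigenvector for $\Lambda_\lambda$, and let $E_x^{\alpha\alpha'}$ be the matrix units in position $x$. Define
\[T(x,y)=\langle f,\tau_{xy}f\rangle,\qquad G(x,y)=\sum_{\alpha,\alpha'\leq R}\big\langle E_x^{\alpha\alpha'}f,E_y^{\alpha\alpha'}f\big\rangle.\]
Then $G$ is positive semidefinite and $G(x,x)\leq R$. For $x\neq y$, the operator $\sum_{\alpha,\alpha'\leq R}E_x^{\alpha'\alpha}E_y^{\alpha\alpha'}$ is $\tau_{xy}$ restricted to the event that both colours are at most $R$. Hence $|G(x,y)|\leq1$ and $|G(x,y)-T(x,y)|\leq\varepsilon_x+\varepsilon_y$. Here $\varepsilon_x$ is the probability under $f^2$ that the colour at $x$ exceeds $R$, so $\sum_x\varepsilon_x=b$.

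Let $A$ be $p_{10}$ with its diagonal set to zero, and let $\eta=1/50$. By \eqref{gap}, the row sums of $A$ lie in $[1-\eta,1]$, and $\|A-\frac1n\one\one^T\|\leq\eta$. The entries of $A$, $A^2$ and $A^3$ are at most $M/n$. Since $A^3\leq p_{30}$ entrywise, Lemma \ref{oct} gives
\[60\Lambda_\lambda\geq\sum_{x\neq y}A^3(x,y)(1-T(x,y))\geq(1-3\eta)n-M-2b-\tr(A^3G).\]
The matrix $AGA$ is positive semidefinite, with trace at most $n+RM$. By (R2), $\sum_{x\neq y}T(x,y)\leq n\lambda_1$. Therefore
\[\tr(A^3G)\leq\tfrac1n\langle A\one,GA\one\rangle+\eta(n+RM)\leq\lambda_1+2b+3\eta n+o(n).\]
Thus $60\Lambda_\lambda\geq(\frac12-6\eta-\frac4{100}-o(1))n\geq0.3n$.
\end{proof}

Let $\cQ$ be the spectral projection of $\cL$ onto $[0,0.4n)$. Suppose that $k>k_0$ and $\Lambda_\lambda<0.4n$. Lemma \ref{energy} gives first $b\leq0.81n$, and then $b\leq1.83\Lambda_\lambda+o(k)$. By \eqref{dim} and Lemma \ref{linear}, for $v\geq0.98t$,
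\begin{equation}\label{mid}
d_\lambda^2e^{-2v\Lambda_\lambda}\leq n^{-0.13\Lambda_\lambda+o(k)}\leq n^{-k/3000}.
\end{equation}
There are at most $2^k$ partitions of level $k$. So the part of $\cQ h_v$ of level above $k_0$ has norm $o(1)$. Since $k_0=o(n)$, we also get
\begin{equation}\label{Qnorm}
\|\cQ h_v\|_2\leq n^{o(n)}\qquad(v\geq0.98t).
\end{equation}
The rest of the spectrum need not be small in $L^2$, because of the rare event that almost no card moves. We bound it in $L^1$ instead.

\begin{lemma}\label{top}
We have $\|(1-\cQ)h_t\|_1\to0$.
\end{lemma}
\begin{proof}
Take $u\in[t/100,t/50]$. Write $h_u=g+g'$, where $g'$ is the part supported on permutations with at least $n/10$ fixed points. Lemma \ref{cll}, applied to indicators, and \eqref{diag} give
\[\|g'\|_1\leq2^n(Cn^{-1/100})^{n/20}\leq n^{-n/3000},\qquad\|g\|_2^2\leq\|g\|_\infty\leq n!\,(M/n)^{0.45n}\leq n^{0.56n}.\]
With $v=t-u$, we have
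\[(1-\cQ)h_t=(1-\cQ)e^{-v\cL}g+e^{-v\cL}g'-\cQ e^{-v\cL}g'.\]
The first term has squared $L^2$ norm at most $n^{-0.78n}n^{0.56n}$. The second has $L^1$ norm $\|g'\|_1$. For the third, $g'$ is a combination of right translates of $h_0$ with total mass $\|g'\|_1$, and right translations commute with $\cL$. So its $L^2$ norm is at most $\|g'\|_1\|\cQ h_v\|_2$, which tends to zero by \eqref{Qnorm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} under \textup{(MF)}]
The first condition on $h^{\leq K}$ in Lemma \ref{key} follows from \eqref{lowMF}. For the second, write
\[h_t-h^{\leq K}=(1-\cQ)h_t+\cQ(h_t-h^{\leq K})-(1-\cQ)h^{\leq K}.\]
The first term is handled by Lemma \ref{top}. By \eqref{lowMF} and \eqref{mid}, the second has squared $L^2$ norm at most $\sum_{k>K}(\xi+1)^k/k!+o(1)$. The third has squared $L^2$ norm at most $(K+1)n^{2K-0.8n}$.
\end{proof}

\section{Star transpositions and other examples}\label{s:ex}
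We now return to the original time scale.

\begin{proof}[Proof of Corollary \ref{gauss}]
Fix $\xi_0>0$, and let $t$ solve $\xi(t)=\xi_0$. Then $t\geq(\frac12-o(1))\trel\log n$, so (LS) holds. By \eqref{u1}, $\max|a(x,y)|\to0$. Lindeberg's theorem shows that, under $\E_*$, the variable $\log\psi$ converges to a normal law with mean $-\xi_0/2$ and variance $\xi_0$. Since $\E_*\psi^2\leq e^{\xi_0}$, we get $\frac12\E_*|\psi-1|\to\erf(\sqrt{\xi_0/8})$. Theorem \ref{main} gives the same limit for $d(t)$. Uniformity follows because $d$ and $\xi$ are decreasing.

The two-point space, the cycle and the path satisfy $\tls=O(\trel)$, and both times are unchanged by taking powers of a graph \cite{DSC}. In each example $\gamma_1$ has multiplicity $m$, and the other nonzero eigenvalues are at least $2\gamma_1$. At the stated time, \eqref{u1} shows that they contribute at most $ne^{-2\gamma_1(2t-u_1)}=o(1)$ to $\xi$. Hence $\xi\to e^{-c}$.
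\end{proof}

Suppose now that $\sum_{x<y}w(x,y)=1-\eta$ with $\eta\geq0$. The discrete-time shuffle applies $\tau_{xy}$ with probability $w(x,y)$, and holds with probability $\eta$. Its density after $v$ steps is $\bar h_v=(1-\cL)^vh_0$.

\begin{lemma}\label{discrete}
Assume that $\xi(t)=O(1)$ and that \textup{(MF)} holds. If $t\leq e^n$ is an integer and $\eta t\to\infty$, then $\|\bar h_t-h_t\|_1\to0$.
\end{lemma}
\begin{proof}
On this time scale, $\cQ$ projects onto the eigenvalues below $\theta_0=0.4n\log n/t$. Jensen's inequality and $\xi=O(1)$ give $2\geq\tr L\geq(1-o(1))n\log n/t$. So $\theta_0<1$ and $t\geq n$.

Multiplication by the sign shows that the spectrum of $\cL$ is symmetric under $\theta\mapsto\theta'=2(1-\eta)-\theta$. If $\theta\leq1$ then $|1-\theta|\leq e^{-\theta}$, and if $\theta>1$ then $|1-\theta|\leq e^{-2\eta-\theta'}$. Let $\cQ'$ project onto the eigenvalues with $\theta>1$ and $\theta'<\theta_0$. Then
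\[\|\cQ\bar h_v\|_2\leq\|\cQ h_v\|_2,\qquad\|\cQ'\bar h_v\|_2\leq e^{-2\eta v}\|\cQ h_v\|_2,\]
and $|1-\theta|\leq e^{-\theta_0}$ on the rest of the spectrum.

Take $u=\lceil t/100\rceil$. A Poisson variable of mean $u$ equals $u$ with probability at least $1/(e\sqrt u)$, so $\bar h_u\leq e\sqrt u\,h_u\leq n^{o(n)}h_u$. The proof of Lemma \ref{top} therefore applies to $\bar h$, with $\cQ+\cQ'$ in place of $\cQ$. It gives $\|(1-\cQ-\cQ')\bar h_t\|_1\to0$. Also $\|\cQ'\bar h_t\|_2\to0$, since $\|\cQ h_t\|_2=O(1)$.

It remains to bound $\cQ(h_t-\bar h_t)$. For $0\leq\theta\leq1$ we have
\[0\leq e^{-t\theta}-(1-\theta)^t\leq\min(1,t\theta^2)\,e^{-t\theta}.\]
The levels above $K$ are thus controlled by \eqref{lowMF} and \eqref{mid}. On the levels up to $K$, the eigenvalues with $t\theta\leq\log^2n$ have $t\theta^2=o(1)$. The others contribute at most $(K+1)n^{2K}e^{-2\log^2n}$ to the squared norm. Letting $n\to\infty$ and then $K\to\infty$ finishes the proof.
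\end{proof}

\begin{proof}[Proof of Corollary \ref{poisson}]
Let $\Pi_B$ be the projection onto the functions that are supported on $B$ and have sum zero.

In the first case, let $B=\{k+1,\dots,n\}$ and let $\omega$ be the probability of each allowed transposition. The nonzero eigenvalues of $L$ are $k\omega$, on the range of $\Pi_B$, and $n\omega$. So
\[p_u=\tfrac1n\one\one^T+e^{-n\omega u}\big(I-\tfrac1n\one\one^T\big)+\big(e^{-k\omega u}-e^{-n\omega u}\big)\Pi_B,\]
and the off-diagonal entries of $p_u$ are at most $1/n$.

In the second case, let $B$ be the less likely half. The nonzero eigenvalues are $2(1-\delta)/n$, on the range of $\Pi_B$, and $2(1-\delta^2)/n$ and $2(1+\delta)/n$. For $x\neq y$ and $u\leq t$, we have $p_u(x,y)\leq t\max w=O(\log n/n)$.

In both cases $\gamma_1t=\log n+c+o(1)$, and the other nonzero eigenvalues exceed $\gamma_1$ by a factor bounded away from $1$. Hence $\|nq_t-e^{-c}\Pi_B\|\to0$ in operator norm. So $\xi=O(1)$ and (MF) holds. Also $\eta\geq1/n$, so Lemma \ref{discrete} and Theorem \ref{main} reduce the problem to computing $d^{\,\textup{ind}}(t)$.

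Let $\tilde p(x,\cdot)$ be the probability measure proportional to $1+e^{-c}\one\{y=x\in B\}$. Then $n\sum_{x,y}(p_t(x,y)-\tilde p(x,y))^2\to0$. The sum over $x$ of the $\chi^2$ divergences therefore tends to zero, and we may replace $p_t$ by $\tilde p$ in $d^{\,\textup{ind}}(t)$. For $\tilde p$, the likelihood ratio depends only on the number of $x\in B$ with $\sigma(x)=x$. This number is binomial under both measures. If $|B|/n\to\rho$, its limits are $\Poi(\rho(1+e^{-c}))$ and $\Poi(\rho)$, which proves both formulas.
\end{proof}

The limit conjectured in \cite{NY} arises by adding an independent $\Poi(\frac12)$ variable, which counts the fixed points outside $B$. This strictly decreases the distance. Indeed, for large $j$ the pairs of counts $(j,0)$ and $(0,j)$ have the same sum, but their likelihood ratios lie on opposite sides of $1$.

\section{Open Questions}\label{s:op}
\subsection{Sparse expanders}
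On a vertex-transitive graph, $\xi(t)=O(1)$ already implies $p_t(x,x)=O(1/n)$, by Cauchy--Schwarz. We expect that no further hypothesis is needed. This would be a sharp form, for such graphs, of the comparison with independent particles conjectured by Oliveira \cite{O}.

\begin{conjecture}
For connected vertex-transitive graphs, \eqref{concl} holds whenever $\xi(t)=O(1)$.
\end{conjecture}

We have not proved this. Expanders of bounded degree and the products $K_m\times K_m$ satisfy neither (LS) nor (MF). For them, Lemma \ref{lsi} acts too slowly, and the interaction between cards in Lemma \ref{energy} is no longer negligible.

\subsection{Slow positions}
If a few positions are touched much more rarely than the rest, then $\xi$ and $np_t(x,x)$ can be unbounded throughout the window. Theorem \ref{main} then does not apply.

\begin{op}
Does $d(t)-d^{\,\textup{ind}}(t)\to0$ hold at all times for every weighted star?
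\end{op}

\end{document}
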